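\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\Mean}{Mean}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\Lim}{Lim}

\title[Absolutely continuous spectrum via tower heights]{Absolutely continuous spectrum of substitutive and $S$-adic subshifts via tower heights}
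\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symbolic dynamics; substitutions; $S$-adic shifts; spectral theory; singular spectrum; Lebesgue spectrum; diffraction}
\subjclass[2020]{37B10, 37A30, 52C23}

\begin{document}

\begin{abstract}
We characterize the primitive substitutions whose spectrum has an absolutely continuous component, with no constant-length assumption. Let $\lambda$ be the Perron--Frobenius eigenvalue of the incidence matrix. Such a component exists if and only if the twisted incidence matrix has an eigenvalue of modulus $\lambda^{p/2}$ along every orbit of period $p$ of an explicit toral endomorphism, and it is then equivalent to Lebesgue measure. It can exist only if the incidence matrix has an eigenvalue of modulus $\sqrt\lambda$ that is not an algebraic conjugate of $\lambda$. These results hold for every self-similar suspension flow, and for the subshift unless the recurrence satisfied by the heights has a repeated root of unity. In particular, all irreducible substitutions, all two-letter substitutions and all bijective substitutions have purely singular spectrum. We also prove singularity for linearly recurrent $S$-adic subshifts with invertible incidence matrices whose heights accumulate on a rationally independent direction. Finally, we give a weakly mixing substitution with a Lebesgue component.
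\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a measure-preserving system splits into a discrete, a singular continuous and an absolutely continuous part. For substitutive subshifts, the discrete part has been understood since the work of Dekking \cite{Dekking} and Host \cite{Host}. Their description was extended to minimal Cantor systems by Durand, Frank and Maass \cite{DFM}, and to subshifts given by a primitive recognizable directive sequence by Berth\'e, Cecchi Bernales and Espinoza \cite{BCE}. In all these works, the eigenvalues are read from the vectors $h_n$ of heights of the Kakutani--Rokhlin towers: roughly speaking, $\theta$ is an eigenvalue when $\theta h_n$ tends to $0$ modulo $1$, up to coboundaries.

In this article, we use the same vectors $\theta h_n$ to study the absolutely continuous part. The Rudin--Shapiro substitution shows that this part may be nontrivial \cite{Que}, and it is an old problem to decide when this happens. Much is known for substitutions of constant length $q$. Queff\'elec \cite{Que} and Bartlett \cite{Bartlett} described their maximal spectral type, and Berlinkov and Solomyak \cite{BerSol} proved that it is singular unless the incidence matrix has an eigenvalue of modulus $\sqrt q$. These results rely on the invariance of certain spectral measures under multiplication by $q$.

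For substitutions of non-constant length, the available tool is a matrix cocycle over a toral endomorphism, called the Fourier matrix cocycle or the spectral cocycle. Its top Lyapunov exponent is at most $\frac12\log\lambda$, and strict inequality rules out an absolutely continuous component. This was proved for diffraction by Baake, G\"ahler and Ma\~nibo \cite{BGM}, following \cite{BFGR}, and by Bufetov and Solomyak for flows \cite{BS20} and for irreducible substitutive subshifts \cite{BS22}. See \cite{Sol} for random directive sequences and \cite{survey} for a recent survey. The strict inequality has then to be checked, and this has been done for particular examples and families. To our knowledge, it was not known whether this condition is necessary for singularity, whether the theorem of Berlinkov and Solomyak survives in non-constant length, or whether an irreducible or two-letter substitution can have a Lebesgue component.

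\subsubsection*{Main results}
We answer these questions. Let $\zeta$ be a primitive aperiodic substitution, with incidence matrix $M$ and Perron--Frobenius eigenvalue $\lambda$.

Our first main result (Theorem~\ref{thm:char}) is a characterization. An absolutely continuous component exists if and only if the cocycle has an eigenvalue of modulus $\lambda^{p/2}$ over every point of period $p$ of an explicit torus, and if and only if its Lyapunov exponent equals $\frac12\log\lambda$. The component is then equivalent to Lebesgue measure. Singularity, when it holds, is always certified by the spectral radius of a single matrix.

Our second main result (Theorem~\ref{thm:eig}) involves the incidence matrix only: \emph{the spectrum is purely singular unless $M$ has an eigenvalue of modulus $\sqrt\lambda$ that is not an algebraic conjugate of $\lambda$.}

Both results hold for the self-similar suspension flow of every primitive aperiodic substitution. For the subshift, we need to assume that the minimal linear recurrence satisfied by $(h_n)$ has no repeated root of unity, and we have not been able to remove this assumption. It holds whenever $M$ is diagonalizable or $\zeta$ has constant length. Thus no assumption is needed in the following consequence (Corollaries~\ref{cor:irr} and~\ref{cor:two}): \emph{a primitive substitution has purely singular spectrum if its characteristic polynomial is irreducible, if it has two letters, or if it is bijective.} The commutative bijective case is due to Bartlett \cite{Bartlett}.

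The method is not restricted to a single substitution. Theorem~\ref{thm:sqrt} describes the absolutely continuous spectrum of linearly recurrent $S$-adic subshifts. Theorem~\ref{thm:Sadic} shows that it is trivial as soon as the incidence matrices are invertible and the normalized heights have one limit point with rationally independent coordinates. In the opposite direction, Proposition~\ref{prop:example} shows that a Lebesgue component does not require any nontrivial eigenvalue.

\subsubsection*{Overall strategy}
The first step replaces Lyapunov exponents by estimates up to multiplicative constants. Linear recurrence turns $L^2$ bounds on twisted ergodic sums into uniform bounds. Together with Lebesgue's differentiation theorem, this shows that, at almost every frequency $\theta$ where the spectral density is positive, the largest twisted sum of length $N$ has order exactly $\sqrt N$, for all $N$.

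Such a two-sided estimate passes to every limit point of the sequence $\theta h_n$ modulo $1$. For almost every $\theta$, these limit points fill a coset of a torus. In the simplest case they include $0$, where the cocycle is just $M$. The use of the distribution of $\theta h_n$ for typical $\theta$ comes from \cite{BS22}, and the idea of finding the obstruction at the zero frequency comes from \cite{BerSol}.

To exclude the conjugates of $\lambda$, we rescale the twisted sums at levels where $\theta h_n$ is close to $0$. This produces a $\frac12$-H\"older path whose derivative has bounded Fourier transform, so that its quadratic covariations with its translates are square-summable. If the increments of the path over unions of tiles were determined by their lengths, no cancellation could occur in these covariations, and the repetitions of tiles would contradict square-summability.

\subsubsection*{Organization}
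Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:sqrt} proves the square-root estimates, and Section~\ref{sec:char} the characterization by periodic orbits. Section~\ref{sec:irr} deals with rationally independent heights and with the conjugates of $\lambda$. Section~\ref{sec:examples} treats two-letter and bijective substitutions, and the weakly mixing example.

\section{Preliminaries}\label{sec:prelim}

\subsection{Subshifts and directive sequences}
We refer to \cite{BCE,Que} for background. Let $\cA$ be an alphabet with at least two letters. The abelianization of a word $w$ is the column vector $\ab(w)=(|w|_a)_{a\in\cA}$, and $\be_a=\ab(a)$. Lengths and frequencies are row vectors, and $\one=(1,\dots,1)$. We write $e(t)=e^{2\pi it}$ and $\TT^\cA=\R^\cA/\Z^\cA$. Norms are Euclidean norms and the associated operator norms. The letters $c$ and $C$ denote positive constants that may change from line to line, and $u\asymp v$ means $cv\le u\le Cv$.

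A subshift $Y\subseteq\cA^\Z$ with language $\cL(Y)$ is \emph{linearly recurrent} if there is $C$ such that every $w\in\cL(Y)$ occurs in every word of $\cL(Y)$ of length at least $C|w|$. It is then uniquely ergodic \cite{Durand}, and spectral notions refer to its invariant measure. The spectrum is \emph{purely singular} if the maximal spectral type is singular with respect to Lebesgue measure. Eigenvalues are allowed.

The incidence matrix $M_\tau$ of a substitution $\tau$ on $\cA$ has columns $\ab(\tau(a))$. Given a directive sequence $\bt=(\tau_n)_{n\ge0}$ of substitutions on $\cA$, we set $\tau_{m,n}=\tau_m\circ\dots\circ\tau_{n-1}$ and denote its incidence matrix by $M_{m,n}$. The subshift generated by the words $\tau_{m,n}(a)$, $n>m$, is $X^{(m)}$, and $X_{\bt}=X^{(0)}$. The \emph{heights} are the coordinates $h_n(a)=|\tau_{0,n}(a)|$ of $h_n=\one M_{0,n}$, and we put $H_n=\sum_ah_n(a)$. Let $S$ be the shift and $B_n(a)=\{\tau_{0,n}(y):y\in X^{(n)},\,y_0=a\}$. The sequence is \emph{recognizable} if, for every $n$, the sets $S^kB_n(a)$ with $a\in\cA$ and $0\le k<h_n(a)$ partition $X_{\bt}$.

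\begin{definition}
We call $\bt$ \emph{linearly recurrent} if it takes finitely many values, its incidence matrices are positive, it is recognizable, and every $X^{(m)}$ is linearly recurrent.
\end{definition}

The last condition is automatic when the $\tau_n$ are proper \cite{Durand}. For a linearly recurrent sequence,
\begin{equation}\label{eq:heights}
h_n(a)\asymp H_n\quad\text{and}\quad 2H_n\le H_{n+1}\le CH_n .
\end{equation}

Let $\zeta$ be a primitive substitution, with incidence matrix $M$ and Perron--Frobenius eigenvalue $\lambda$. Its subshift $X_\zeta$ is linearly recurrent \cite{DHS}. If $X_\zeta$ is aperiodic and $M$ is positive, the constant sequence $(\zeta)_{n\ge0}$ is recognizable \cite{Mosse}, hence linearly recurrent, and $H_n\asymp\lambda^n$. Let $\ell$ be a positive vector with $\ell M=\lambda\ell$ and with coordinates in $\Q(\lambda)$. The \emph{self-similar flow} of $\zeta$ is the suspension flow over $X_\zeta$ in which the letter $a$ is a tile of length $\ell(a)$. Neither system changes when $\zeta$ is replaced by a power. If $X_\zeta$ is periodic, both have discrete spectrum.

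\subsection{Twisted incidence matrices}
For a word $w$ and $x\in\TT^\cA$, define
\[
\Phi(w,x)=\sum_{0\le i<|w|}e\bigl(x\cdot\ab(w_{[0,i)})\bigr)\,\be_{w_i}\in\CC^\cA .
\]
Then
\begin{equation}\label{eq:concat}
\Phi(ww',x)=\Phi(w,x)+e(x\cdot\ab(w))\,\Phi(w',x).
\end{equation}
The \emph{twisted incidence matrix} $\cM_\tau(x)$ has columns $\Phi(\tau(a),x)$. Up to conventions, it is the matrix of \cite{BGM,BS20}. One has $\cM_\tau(0)=M_\tau$ and $\Phi(\tau(w),x)=\cM_\tau(x)\Phi(w,xM_\tau)$. Writing $\cM_{m,n}$ for the twisted matrix of $\tau_{m,n}$, we get
\begin{equation}\label{eq:cocycle}
\cM_{m,k}(x)=\cM_{m,n}(x)\,\cM_{n,k}(xM_{m,n})\qquad(m\le n\le k).
\end{equation}
For a single substitution $\zeta$, we write $\cM_n$ for the twisted matrix of $\zeta^n$.

\subsection{Diffraction and spectral measures}
Let $Y$ be a linearly recurrent subshift, let $s$ be a positive vector, and let $x\in\TT^\cA$. Fix $y\in Y$, and tile the half-line with tiles of lengths $s(y_0),s(y_1),\dots$, whose left endpoints are $t_i=s\cdot\ab(y_{[0,i)})$. For $\varphi\in C_c^\infty(\R)$, put
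\[
g_\varphi(t)=\sum_{i\ge0}\varphi(t_i-t)\,e\bigl(x\cdot\ab(y_{[0,i)})\bigr)\,\be_{y_i}.
\]
For large $t$, the norm $\|g_\varphi(t)\|$ depends only on the tiles near $t$ and on their position relative to $t$, because the earlier tiles contribute a common factor of modulus one. By unique ergodicity, $\Mean\|g_\varphi\|^2=\lim_{T\to\infty}\frac1T\int_0^T\|g_\varphi\|^2$ exists. This is a nonnegative, translation-invariant Hermitian form in $\varphi$, bounded by $C\|\varphi\|_\infty^2$ on functions supported in $[0,1]$. By the Bochner--Schwartz theorem, there is a positive measure $\sigma=\sigma_{Y,s,x}$ on $\R$ with
\begin{equation}\label{eq:diffraction}
\Mean\|g_\varphi\|^2=\int|\hat\varphi|^2\,d\sigma,\qquad\text{where }\hat\varphi(\xi)=\int\varphi(t)e(-\xi t)\,dt .
\end{equation}
Replacing $\varphi(t)$ by $\varphi(t)e(\theta t)$ shows that $\sigma$ is translation bounded. For $x=0$, it is the sum over the letters of their diffraction measures \cite{Hof}. We denote by $\rho_{Y,s,x}$ the density of its absolutely continuous part.

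To treat subshifts and flows together, we let $s_m$ be the vector of lengths of the level-$m$ tiles. Thus $s_m=h_m$ for the subshift of a linearly recurrent directive sequence, and $s_m=\lambda^m\ell$ for the self-similar flow of an aperiodic substitution. Spectral measures of subshifts are lifted periodically to $\R$. The following fact is standard.

\begin{lemma}\label{lem:type}
A Borel set is null for the maximal spectral type if and only if it is null for all the measures $\sigma_{X^{(m)},s_m,0}$, $m\ge0$.
\end{lemma}
\begin{proof}
For the subshift, Poisson summation identifies $\sigma_{X^{(m)},h_m,0}$ with the sum of the spectral measures of the indicator functions of the bases $B_m(a)$. A cylinder function is constant on all the sets $S^kB_m(a)$, except for a bounded number of them at both ends of each tower, whose total measure tends to $0$. So the shifts of these indicator functions span a dense subspace of $L^2$.

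For the flow, the coordinates of $g_\varphi$, built on the level-$m$ tiles, are continuous observables evaluated along an orbit. The sum of their spectral measures is $|\hat\varphi|^2\sigma_{X^{(m)},s_m,0}$, up to a reflection which preserves $\sigma_{X^{(m)},s_m,0}$. These observables span a dense subspace for the same reason.
\end{proof}

\section{General characterization of the absolutely continuous spectrum}\label{sec:sqrt}

\subsection{Statements}
For a subshift $Y$, we measure the twisted sums by
\[
D_N(x)=N^{-1/2}\max\bigl\{\|\Phi(w,x)\|:w\in\cL(Y),\ |w|\le N\bigr\}.
\]

\begin{proposition}\label{prop:sqrt}
Let $Y$ be a linearly recurrent subshift, let $s$ be a positive vector, let $x\in\TT^\cA$, and put $\rho=\rho_{Y,s,x}$. There are constants $c,C>0$, depending only on $Y$ and $s$, such that for almost every $\theta\in\R$:
\begin{enumerate}
\item $\displaystyle\limsup_{N\to\infty}\ \sup_{|\theta'-\theta|\le R/N}D_N(x+\theta's)\le C\sqrt{\rho(\theta)}$ for every $R>0$;
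\item $\displaystyle\liminf_{N\to\infty}D_N(x+\theta s)\ge c\sqrt{\rho(\theta)}$.
\end{enumerate}
\end{proposition}

The fact that $C$ does not depend on $R$ will be used in Section~\ref{sec:irr}. In terms of twisted matrices, we obtain the following dichotomy.

\begin{theorem}\label{thm:sqrt}
Let $\bt$ be a linearly recurrent directive sequence, let $m\ge0$, let $s$ be a positive vector, let $x\in\TT^\cA$, and put $\rho=\rho_{X^{(m)},s,x}$. For almost every $\theta\in\R$:
\begin{enumerate}
\item if $\rho(\theta)=0$, then $\|\cM_{m,n}(x+\theta s)\|=o(H_n^{1/2})$ as $n\to\infty$;
\item if $\rho(\theta)>0$, then $\|\cM_{m,n}(x+\theta s)\|\asymp H_n^{1/2}$, with constants independent of $n\ge m$.
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:type}, the absolutely continuous part of the maximal spectral type of $X_{\bt}$ is thus equivalent to Lebesgue measure on the set of $\theta$ for which $\|\cM_{m,n}(\theta h_m)\|\asymp H_n^{1/2}$ for some $m$.

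\subsection{Proofs of Proposition~\ref{prop:sqrt} and Theorem~\ref{thm:sqrt}}

\begin{proof}[Proof of Proposition~\ref{prop:sqrt}]
Let $\sigma=\sigma_{Y,s,x}$. By Lebesgue's differentiation theorem, for almost every $\theta$ the total variation of $\sigma-\rho(\theta)\,d\xi$ on $[\theta-r,\theta+r]$ is $o(r)$ as $r\to0$. Fix such a $\theta$. For $\psi\in C_c^\infty((0,1))$, $L\ge1$ and $\theta'\in\R$, define
\[
G_\psi(t)=\sum_{i\ge0}\psi\Bigl(\frac{t_i-t}{L}\Bigr)\,e\bigl((x+\theta's)\cdot\ab(y_{[0,i)})\bigr)\,\be_{y_i}.
\]
We apply \eqref{eq:diffraction} to $\varphi(t)=\psi(t/L)e(\theta't)$. Since $\hat\psi$ decays rapidly and $\sigma$ is translation bounded, the choice of $\theta$ gives, for every fixed $R'$,
\begin{equation}\label{eq:mean}
\Mean\|G_\psi\|^2=L^2\int|\hat\psi(L(\xi-\theta'))|^2\,d\sigma(\xi)=L\bigl(\rho(\theta)\|\psi\|_2^2+o(1)\bigr)
\end{equation}
as $L\to\infty$, uniformly for $|\theta'-\theta|\le R'/L$.

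We first turn \eqref{eq:mean} into a uniform bound. As $LG_\psi'=-G_{\psi'}$, Sobolev's inequality on an interval gives, for every $t\ge0$,
\[
\|G_\psi(t)\|^2\le\frac CL\int_t^{t+L}\bigl(\|G_\psi\|^2+\|G_{\psi'}\|^2\bigr).
\]
The integral depends only on the tiles meeting $[t,t+2L]$ and on their position relative to $t$. By linear recurrence, every interval of length $CL$ contains a translate of this configuration. Hence the right-hand side is at most $C\Mean(\|G_\psi\|^2+\|G_{\psi'}\|^2)$, and
\begin{equation}\label{eq:sup}
\sup_{t\ge0}\|G_\psi(t)\|^2\le CL\bigl(\rho(\theta)(\|\psi\|_2^2+\|\psi'\|_2^2)+o(1)\bigr),
\end{equation}
with the same uniformity in $\theta'$.

We now remove the smoothing. Choose once and for all nonnegative functions $\psi_0,\psi_1\in C_c^\infty((0,1))$ such that
\[
\psi_0(u)+\sum_{j\ge1}\bigl(\psi_1(2^ju)+\psi_1(2^j(1-u))\bigr)=1\qquad(0<u<1).
\]
A word $w\in\cL(Y)$ with $|w|\le N$ occupies an interval of the tiling, of length $L\le N\max s$. Rescaling the partition of unity to this interval splits $\Phi(w,x+\theta's)$, up to its first term and a factor of modulus one, into smoothed sums. There are at most two of them at each scale $2^{-j}L$, and they involve only three functions $\psi$.

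Let $\varepsilon>0$ and $|\theta'-\theta|\le R/N$. We apply \eqref{eq:sup} with $R'=R\max s$ at all the scales larger than a suitable $L_0=L_0(\varepsilon,R)$. The smaller scales involve $O(L_0)$ letters in total. Therefore
\[
\|\Phi(w,x+\theta's)\|\le C\sum_{j\ge0}\bigl(2^{-j}L(\rho(\theta)+\varepsilon)\bigr)^{1/2}+CL_0\le C\bigl(N(\rho(\theta)+\varepsilon)\bigr)^{1/2}+CL_0 .
\]
This proves (1).

For (2), take $L=N\min s$. The sum defining $G_{\psi_0}(t)$ involves at most $N$ consecutive letters. Summation by parts gives $\|G_{\psi_0}(t)\|\le\|\psi_0'\|_1N^{1/2}D_N(x+\theta s)$ when $\theta'=\theta$, and we conclude by \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
Let $\theta$ satisfy the conclusions of Proposition~\ref{prop:sqrt} for $Y=X^{(m)}$, and put $z=x+\theta s$. The columns of $\cM_{m,n}(z)$ are twisted sums over words of length at most $CH_n$. This gives (1) and the upper bound in (2).

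For the lower bound, let $j\ge1$ and $N=\min_a|\tau_{m,n+j}(a)|$, so that $N\ge c2^jH_n$ by \eqref{eq:heights}. By the prefix--suffix decomposition, a word of $\cL(X^{(m)})$ of length at most $N$ is a concatenation of words $\tau_{m,k}(a)$ with $m\le k\le n+j$, a bounded number of them for each $k$. We use the upper bound for $k\le n$, and \eqref{eq:cocycle} for $k>n$. Together with \eqref{eq:concat}, this gives
\[
N^{1/2}D_N(z)\le C\sum_{k=m}^{n+j}\|\cM_{m,k}(z)\|\le C'H_n^{1/2}+C_j\|\cM_{m,n}(z)\|,
\]
where $C'$ does not depend on $j$ or $n$, and $C_j$ does not depend on $n$. For large $j$, the left-hand side is at least $c(2^j\rho(\theta)H_n)^{1/2}$. It suffices to fix $j$ so large that this exceeds $2C'H_n^{1/2}$.
\end{proof}

\section{Characterization through periodic orbits}\label{sec:char}

\subsection{Statements}
In this section, $\zeta$ is a primitive aperiodic substitution. For the subshift, we need the following condition.
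\begin{itemize}
\item[(H)] The monic polynomial $P$ of least degree with $\one P(M)=0$ has no multiple root that is a root of unity.
\end{itemize}
We replace $\zeta$ by a power, so that $M$ is positive, $M$ and $M^2$ have the same rank, and $1$ is the only root of unity that can be an eigenvalue of $M$ or a quotient of two eigenvalues. We then say that $\zeta$ is \emph{prepared}. Condition (H) is inherited by powers.

To each of the two systems we attach a rational vector $\gamma$ with $\gamma M=\gamma$ and a rational subspace $V$ of $\R^\cA$.
\begin{itemize}
\item For the self-similar flow, $\gamma=0$ and $V$ is the smallest rational subspace containing $\ell$.
\item For the subshift, assuming (H), $\gamma$ is the component of $\one$ in the generalized eigenspace of the eigenvalue $1$, and $V$ is spanned by the vectors $h_n-\gamma$, $n\ge1$. If $1$ is not an eigenvalue, then $\gamma=0$.
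\end{itemize}
Let $K$ and $\cT$ be the images in $\TT^\cA$ of $V$ and of $\R\gamma+V$. They are subtori, invariant under $x\mapsto xM$. We define
\[
\chi=\inf_{n\ge1}\frac1n\int_{\cT}\log\|\cM_n(x)\|\,dx,
\]
where $dx$ is the Haar measure of $\cT$.

\begin{theorem}\label{thm:char}
Let $\zeta$ be a prepared primitive aperiodic substitution. Consider either its self-similar flow or, if \textup{(H)} holds, its subshift. The following conditions are equivalent:
\begin{enumerate}
\item the spectrum is not purely singular;
\item Lebesgue measure is absolutely continuous with respect to the maximal spectral type;
\item for all $p\ge1$ and $x\in\cT$ with $xM^p=x$, the matrix $\cM_p(x)$ has an eigenvalue of modulus $\lambda^{p/2}$;
\item for all such $p$ and $x$, the spectral radius of $\cM_p(x)$ is at least $\lambda^{p/2}$;
\item $\chi=\frac12\log\lambda$.
\end{enumerate}
\end{theorem}

Taking $x=0$ in (3) already extends the theorem of \cite{BerSol} to non-constant length. Moreover, the torus of the flow is contained in that of the subshift, by Lemma~\ref{lem:torus} below. This gives the following consequence.

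\begin{corollary}\label{cor:flow}
If \textup{(H)} holds and the self-similar flow has purely singular spectrum, then so does the subshift.
\end{corollary}

\subsection{Preparatory lemmas}

\begin{lemma}\label{lem:torus}
In both cases, $V$ contains $\ell$ and the vectors $s_n-\gamma$, $n\ge1$, and $x\mapsto xM$ is an ergodic surjective endomorphism of $K$. Moreover, $|(s_n-\gamma)\cdot v|\to\infty$ for every $v\in\Z^\cA$ that is not orthogonal to $V$.
\end{lemma}
\begin{proof}
For the flow, $V\otimes\CC$ is spanned by the Galois conjugates of $\ell$, so the eigenvalues of $M$ on $V$ are the conjugates of $\lambda$. If $v$ is not orthogonal to $V$, then $\ell\cdot v\ne0$, and $s_n\cdot v=\lambda^n\ell\cdot v$.

For the subshift, $\lambda^{-n}(h_n-\gamma)$ tends to a positive multiple of $\ell$, so $\ell\in V$. The vector $h_1-\gamma$ has no component for the eigenvalues $0$ and $1$. If $v$ is not orthogonal to $V$, then for every constant $r$ the sequence $(h_n-\gamma)\cdot v-r$, $n\ge1$, is a nonzero linear recurrence sequence. No quotient of two of its distinct characteristic roots is a root of unity. By the Skolem--Mahler--Lech theorem \cite{EPSW}, such a sequence has finitely many zeros. The numbers $(h_n-\gamma)\cdot v$ are rational with bounded denominators, so they tend to infinity in modulus.

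In both cases, no eigenvalue of $M$ on $V$ is zero or a root of unity, which gives surjectivity and ergodicity.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $V$ be a rational subspace of $\R^\cA$, with image $K$ in $\TT^\cA$. Let $(a_n)$ be a sequence in $V$ such that $|a_n\cdot v|\to\infty$ for every $v\in\Z^\cA$ not orthogonal to $V$. Then, for almost every $\theta\in\R$, every point of $K$ is a limit point of $(\theta a_n)$.
\end{lemma}
\begin{proof}
Otherwise, there are a bounded set $E$ of positive measure and a nonempty open set $O\subseteq K$ such that $\theta a_n\notin O$ for all $\theta\in E$ and all $n\ge n_0$. But by the Riemann--Lebesgue lemma, the image of the normalized Lebesgue measure of $E$ under $\theta\mapsto\theta a_n$ converges weakly to the Haar measure of $K$.
\end{proof}

We call $x\in\TT^\cA$ \emph{diffusive} if there is a complex square matrix $U$ such that $\|U\cM_k(x)\|\asymp\lambda^{k/2}$ for $k\ge0$.

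\begin{lemma}\label{lem:diffusive}
\begin{enumerate}
\item If $\|\cM_n(z)\|\asymp\lambda^{n/2}$, then every limit point of $(zM^n)$ is diffusive.
\item If $x$ is diffusive, then $\inf_k\lambda^{-k/2}\|\cM_k(x)\|>0$. If moreover $xM^p=x$, then $\cM_p(x)$ has an eigenvalue of modulus $\lambda^{p/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $zM^n\to x$ and $\lambda^{-n/2}\cM_n(z)\to U$ along a subsequence. By \eqref{eq:cocycle}, $U\cM_k(x)$ is the limit of $\lambda^{-n/2}\cM_{n+k}(z)$ along this subsequence. This proves (1).

The first assertion of (2) is clear. If $xM^p=x$ and $A=\cM_p(x)$, then $\|UA^k\|\asymp\lambda^{pk/2}$. So $\lambda^{p/2}$ is the spectral radius of $A$ on the invariant subspace generated by the rows of $U$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:char}}

\begin{proof}
The implications $(2)\Rightarrow(1)$ and $(3)\Rightarrow(4)$ are clear. We prove $(1)\Rightarrow(4)\Rightarrow(5)$, and that (5) implies (2) and (3). Since $\ell\in V$, distinct prefixes of a word define distinct characters of $\cT$. Parseval's identity therefore gives
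\begin{equation}\label{eq:parseval}
\int_{\cT}\|\cM_n(x)\|^2\,dx\le H_n\le C\lambda^n .
\end{equation}
In particular, $\chi\le\frac12\log\lambda$ by Jensen's inequality.
\smallskip

Assume (1). By Lemma~\ref{lem:type} and Theorem~\ref{thm:sqrt}, there are $m$ and a set $E$ of positive measure such that $\|\cM_n(\theta s_m)\|\asymp\lambda^{n/2}$ for each $\theta\in E$. By Lemmas~\ref{lem:torus} and~\ref{lem:dense}, we may assume that every point of $\theta\gamma+K$ is a limit point of $\theta s_mM^n=\theta s_{m+n}$. All these points are diffusive, by Lemma~\ref{lem:diffusive}.

Let $x\in\cT$ satisfy $xM^p=x$, and write $x=\theta_0\gamma+x'$ with $x'\in K$. Since $\gamma M=\gamma$, all the points $\theta\gamma+x'$ are fixed by $M^p$. Put $A(\theta)=\cM_p(\theta\gamma+x')$. For $\theta\in E$, this matrix has an eigenvalue of modulus $\lambda^{p/2}$, so
\[
\det\bigl(A(\theta)\otimes\overline{A(\theta)}-\lambda^p\,\mathrm{Id}\bigr)=0 .
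\]
The left-hand side is a trigonometric polynomial in $\theta$, hence it vanishes identically. Thus $A(\theta_0)$ has two eigenvalues $\eta,\eta'$, possibly equal, with $\eta\overline{\eta'}=\lambda^p$. This proves (4).
\smallskip

Assume (4), and fix $n\ge1$ and $\theta\in\R$. For a prime $q$, let $F_q=\theta\gamma+\{x'\in K:qx'=0\}$. If $q$ is large, $M$ permutes this finite set. Let $p$ be the order of the permutation. For $x\in F_q$,
\[
\lambda^{np/2}\le\|\cM_{np}(x)\|\le\prod_{0\le i<p}\|\cM_n(xM^{ni})\| .
\]
Taking logarithms and summing over $x$, we see that the average of $\log\|\cM_n\|$ over $F_q$ is at least $\frac n2\log\lambda$. As $q\to\infty$, the sets $F_q$ equidistribute in $\theta\gamma+K$. Since $\log\|\cM_n\|$ is upper semicontinuous and bounded above, its average over $\theta\gamma+K$ is also at least $\frac n2\log\lambda$. Averaging over $\theta$ gives (5).
\smallskip

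Assume (5), and put $Z_n=\lambda^{-n}\|\cM_n\|^2$. Then $\int_{\cT}\log Z_n\ge0$, and $\int_{\cT}Z_n\le C$ by \eqref{eq:parseval}. So the negative part of $\log Z_n$ has integral at most $C$. By Fatou's lemma, the set where $Z_n\to0$ has Haar measure zero.

On the other hand, Theorem~\ref{thm:sqrt} shows that, on every line $x+\R\ell$, almost every point satisfies either $Z_n\to0$ or $Z_n\asymp1$. The Haar measure of $\cT$ is invariant under translation by $\R\ell$. By Fubini's theorem, this alternative holds almost everywhere in $\cT$. Hence $Z_n\asymp1$ at almost every point of $\cT$.

By ergodicity, almost every point of $\theta\gamma+K$ has the whole of this coset as its set of limit points. Lemma~\ref{lem:diffusive}(1) then shows that
\begin{equation}\label{eq:alldiffusive}
\text{for almost every $\theta$, every point of $\theta\gamma+K$ is diffusive.}
\end{equation}
In particular, $\theta s_1$ is diffusive for almost every $\theta$, so $\|\cM_n(\theta s_1)\|$ is not $o(\lambda^{n/2})$. By Theorem~\ref{thm:sqrt}, the density $\rho_{X_\zeta,s_1,0}$ is positive almost everywhere, and (2) follows from Lemma~\ref{lem:type}. Finally, with $A(\theta)$ as above, \eqref{eq:alldiffusive} shows that $A(\theta)$ has an eigenvalue of modulus $\lambda^{p/2}$ for almost every $\theta$. By continuity this holds for every $\theta$, which is (3).
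\end{proof}

\section{Rationally independent heights and singularity}\label{sec:irr}

\subsection{Statements}

\begin{theorem}\label{thm:Sadic}
Let $\bt$ be a linearly recurrent directive sequence whose incidence matrices have nonzero determinant. If $(h_n/H_n)_{n\ge0}$ has a limit point with rationally independent coordinates, then $X_{\bt}$ has purely singular spectrum.
\end{theorem}

\begin{theorem}\label{thm:eig}
Let $\zeta$ be a primitive substitution. Assume that every eigenvalue of $M$ of modulus $\sqrt\lambda$, if there is any, is an algebraic conjugate of $\lambda$. Then the self-similar flow of $\zeta$ has purely singular spectrum. If \textup{(H)} holds, so does the subshift $X_\zeta$.
\end{theorem}

\begin{corollary}\label{cor:irr}
If a primitive substitution has an irreducible characteristic polynomial, then its subshift and its self-similar flow have purely singular spectrum.
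\end{corollary}

\begin{remark}
Suppose that $\bt$ contains arbitrarily many consecutive copies of a block whose product matrix has an irreducible characteristic polynomial. Then $h_n/H_n$ accumulates on the left Perron--Frobenius eigenvector of this product, whose coordinates are rationally independent. Moreover, recognizability is automatic for aperiodic minimal subshifts when the matrices have nonzero determinant \cite{BSTY}.

Consider then a finite set of positive proper substitutions with nonzero determinants, one product of which has an irreducible characteristic polynomial. By Theorem~\ref{thm:Sadic}, for any Bernoulli measure of full support, almost every directive sequence gives a purely singular spectrum. No estimate of a twisted Lyapunov exponent is needed; compare with \cite{Sol}.
\end{remark}

Both theorems follow from the next proposition.

\begin{proposition}\label{prop:key}
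Let $\bt$ be a linearly recurrent directive sequence, let $m\ge0$, let $s$ be a positive vector, and put $s_n=sM_{m,n}$ for $n\ge m$. Let $\theta$ satisfy $\rho_{X^{(m)},s,0}(\theta)>0$ and the conclusions of Proposition~\ref{prop:sqrt} and Theorem~\ref{thm:sqrt} with $x=0$. Let $n_k\to\infty$ be such that, for every $j\ge0$, the substitution $\tau_{n_k-j-1}$ is eventually constant, $\theta s_{n_k-j}\to0$ in $\TT^\cA$, and the limits
\[
L_j=\lim_{k\to\infty}H_{n_k}^{-1}s_{n_k-j},\qquad U_j=\lim_{k\to\infty}H_{n_k}^{-1/2}\cM_{m,n_k-j}(\theta s)
\]
exist. Then there are $j\ge0$ and $v\in\Z^\cA$ such that $L_j\cdot v=0$ and $U_jv\ne0$.
\end{proposition}

\subsection{Preparatory lemmas}
We work under the hypotheses of Proposition~\ref{prop:key}. Put $\delta_j=\sum_bL_j(b)$. By \eqref{eq:heights} and Theorem~\ref{thm:sqrt},
\begin{equation}\label{eq:scales}
L_j(b)\asymp\delta_j\asymp\delta_{j+1},\qquad\delta_j\to0,\qquad\|U_j\|\asymp\delta_j^{1/2}.
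\end{equation}
Fix a letter $a$ and let $I_0=[0,L_0(a)]$. The word $\tau_{n_k-j,n_k}(a)$ does not depend on $k$ for large $k$. It cuts $I_0$ into \emph{tiles of depth $j$}, a tile of type $b$ having length $L_j(b)$. By positivity, every tile of depth $j$ contains tiles of depth $j+1$ of all types.

By a \emph{path} we mean a $\frac12$-H\"older function $W\colon\R\to\CC^\cA$ that is constant near $-\infty$ and near $+\infty$. We write $\widetilde W(\xi)=\int e(\xi t)\,dW(t)$, the integral being defined by integration by parts.

\begin{lemma}\label{lem:paths}
There are paths $W_{j,b}$, for $j\ge0$ and $b\in\cA$, with a common H\"older constant, such that:
\begin{enumerate}
\item $W_{j,b}(t)=0$ for $t\le0$, and $W_{j,b}(t)=U_j\be_b$ for $t\ge L_j(b)$;
\item $\|\widetilde W_{j,b}(\xi)\|\le C\delta_j^{1/2}$ for all $\xi\in\R$;
\item the path $W=W_{0,a}$ satisfies $W(t)=W(\alpha)+W_{j,b}(t-\alpha)$ on every tile of depth $j$, type $b$ and left endpoint $\alpha$.
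\end{enumerate}
\end{lemma}
\begin{proof}
Let $H=H_{n_k}$, $w=\tau_{m,n_k-j}(b)$ and $t_i=s\cdot\ab(w_{[0,i)})$. Define
\[
W_{j,b}^k(t)=H^{-1/2}\sum_{0\le i<|w|,\ t_i<tH}e(\theta t_i)\,\be_{w_i}.
\]
Since $\sup_ND_N(\theta s)<\infty$, we have $\|W_{j,b}^k(t)-W_{j,b}^k(t')\|\le C(|t-t'|+1/H)^{1/2}$. By the Arzel\`a--Ascoli argument, along a subsequence, all the $W_{j,b}^k$ converge uniformly to paths satisfying (1).

Next, $\int e(\xi t)\,dW^k_{j,b}(t)=H^{-1/2}\Phi(w,(\theta+\xi/H)s)$. So (2) follows from Proposition~\ref{prop:sqrt}(1), whose constant does not depend on $R$.

Finally, $\tau_{m,n_k}(a)$ is the image of $\tau_{n_k-j,n_k}(a)$ under $\tau_{m,n_k-j}$. The phases that appear in \eqref{eq:concat} for this decomposition are the numbers $e(\theta s_{n_k-j}\cdot\ab(u))$, where $u$ is a prefix of the fixed word $\tau_{n_k-j,n_k}(a)$. They tend to $1$, which gives (3).
\end{proof}

We now introduce a deterministic version of the quadratic covariation of stochastic calculus. By \eqref{eq:scales}, there are letters $b_i$ with $\|U_i\be_{b_i}\|\ge c\delta_i^{1/2}$. Put $\varepsilon_i=L_i(b_i)$ and $\Delta_iP(t)=P(t+\varepsilon_i)-P(t)$. Let $\Lim$ denote the limit along a fixed nonprincipal ultrafilter. For two paths $P,Q$ and a Borel set $B\subseteq\R$, define
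\[
[P,Q]_B=\Lim_{i}\ \frac1{\varepsilon_i}\int_B\langle\Delta_iP(t),\Delta_iQ(t)\rangle\,dt,\qquad[P,Q]=[P,Q]_\R .
\]
The normalized integrands are uniformly bounded, and are supported in a fixed bounded set. Hence $B\mapsto[P,Q]_B$ is a complex measure with bounded density, and it is nonnegative when $P=Q$. Its restriction to an interval depends only on the increments of $P$ and $Q$ on that interval. We write $Q^r(t)=Q(t+r)$.

\begin{lemma}\label{lem:bessel}
\begin{enumerate}
\item For all paths $P,Q$, one has $\sum_{r\in\R}|[P,Q^r]|^2\le\|\widetilde P\|_\infty^2\|\widetilde Q\|_\infty^2$.
\item For every interval $I\subseteq I_0$, one has $[W,W]_I\ge c|I|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_i(\xi)=\sin^2(\pi\varepsilon_i\xi)/(\pi^2\varepsilon_i\xi^2)$ be the Fej\'er kernel. By Plancherel's theorem,
\[
\frac1{\varepsilon_i}\int\langle\Delta_iP,\Delta_iQ^r\rangle\,dt=\int\langle\widetilde P(\xi),\widetilde Q(\xi)\rangle\,e(r\xi)\,F_i(\xi)\,d\xi .
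\]
Moreover, $\int e(r\xi)F_i(\xi)\,d\xi=\max(0,1-|r|/\varepsilon_i)$. So any finite family of distinct characters $e(r\xi)$ is orthonormal for the probability measure $F_i\,d\xi$ once $i$ is large. Bessel's inequality gives (1).

If $\alpha$ is the left endpoint of a tile of depth $i$ and type $b_i$, then $\|\Delta_iW(\alpha)\|\ge c\delta_i^{1/2}$. By the H\"older property, $\|\Delta_iW\|\ge\frac c2\delta_i^{1/2}$ on an interval of length $c'\delta_i$ starting at $\alpha$. Every tile of depth $i-1$ contains such an interval, and (2) follows from \eqref{eq:scales}.
\end{proof}

The next lemma is the main point. It shows that, if Proposition~\ref{prop:key} fails, then $W$ correlates with a translate only where the two paths have the same increments.

\begin{lemma}\label{lem:positive}
Assume that, for all $j\ge0$ and $v\in\Z^\cA$, the relation $L_j\cdot v=0$ implies $U_jv=0$. Let $r\in\R$, $J=I_0\cap(I_0-r)$ and $D=W^r-W$. Let $Z$ be the union of those level sets of $D|_J$ that have positive Lebesgue measure. Then $[W,W^r]=[W,W]_Z$.
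\end{lemma}
\begin{proof}
Outside $J$, one of the two paths is locally constant, so $[W,W^r]=[W,W^r]_J$. Let $Z'$ be a level set of $D|_J$. Then $\Delta_iD$ vanishes on $Z'\cap(Z'-\varepsilon_i)$, and the measure of $Z'\setminus(Z'-\varepsilon_i)$ tends to $0$. Hence $[W,D]_{Z'}=0$. As $Z$ is a countable union of level sets, we get $[W,W^r]_Z=[W,W]_Z$. It remains to prove that $[W,W^r]_B=0$ for every compact set $B\subseteq J\setminus Z$.

For $j\ge0$, cut $J$ into the nondegenerate intervals $I\cap(I'-r)$, where $I$ and $I'$ are tiles of depth $j$. There are at most $C/\delta_j$ such pieces. Let $B_j$ be the union of those that meet $B$. Since $B$ is compact, $[W,W^r]_{B_j}$ tends to $[W,W^r]_B$.

If $I$ and $I'$ have types $b$ and $b'$ and left endpoints $\alpha$ and $\alpha'$, we give the piece the \emph{label} $(b,b',o)$, where $o=r+\alpha-\alpha'$. By Lemma~\ref{lem:paths}(1) and (3), the covariation of $W$ and $W^r$ on this piece is
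\[
\kappa_j(b,b',o)=[W_{j,b},(W_{j,b'})^o].
\]
By Lemmas~\ref{lem:paths}(2) and~\ref{lem:bessel}(1), the sum of $|\kappa_j|^2$ over all labels is at most $C\delta_j^2$. Let $N_j(b,b',o)$ be the number of pieces that meet $B$ and have this label. The Cauchy--Schwarz inequality and the bound $\sum N_j\le C/\delta_j$ give
\begin{equation}\label{eq:CS}
|[W,W^r]_{B_j}|\le C\delta_j\Bigl(\sum N_j^2\Bigr)^{1/2}\le C\bigl(\delta_j\max N_j\bigr)^{1/2}.
\end{equation}

We now use the assumption. We have $\alpha'-\alpha=L_j\cdot v$ and $W(\alpha')-W(\alpha)=U_jv$, where $\pm v$ is the abelianization of the word read between $\alpha$ and $\alpha'$. So the vector $W(\alpha')-W(\alpha)$ is determined by $\alpha'-\alpha$, hence by the label. By the H\"older property, $D$ stays within $C\delta_j^{1/2}$ of this vector on the whole tile $I$. Distinct pieces with the same label come from distinct tiles $I$, each of length at least $c\delta_j$. Therefore
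\[
\delta_j\max N_j\le C\sup_{z\in\CC^\cA}\bigl|\{t:\dist(t,B)\le\delta_j,\ \|D(t)-z\|\le C\delta_j^{1/2}\}\bigr| .
\]
The right-hand side tends to $0$. Otherwise, a limit point $z$ of almost maximizing vectors would make $B\cap D^{-1}(z)$ a set of positive measure, whereas $B$ is disjoint from $Z$. By \eqref{eq:CS}, we conclude that $[W,W^r]_B=0$.
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that the conclusion fails, so that Lemma~\ref{lem:positive} applies. Let $j\ge3$. By positivity, a tile of depth $j-2$ and type $a$ contains two tiles of depth $j$ and type $a$, say $I$ and $I+r_j$, where $0<r_j\le\delta_{j-2}$. We make the same choice in all the tiles of depth $j-2$ and type $a$.

By Lemma~\ref{lem:paths}(3), the function $W^{r_j}-W$ is constant on each of the chosen tiles $I$. Every tile of depth $j-3$ contains one of them, so their total length is at least $c$, by \eqref{eq:scales}. Lemmas~\ref{lem:positive} and~\ref{lem:bessel}(2) give $[W,W^{r_j}]\ge c$, with $c$ independent of $j$.

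The sequence $(r_j)$ is positive and tends to $0$, so it takes infinitely many values. Since $\widetilde W$ is bounded, this contradicts Lemma~\ref{lem:bessel}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sadic}]
Suppose that the spectrum is not purely singular. By Lemma~\ref{lem:type}, there are $m$ and a set $E$ of positive measure whose elements satisfy the assumptions made on $\theta$ in Proposition~\ref{prop:key} before the choice of $(n_k)$, with $s=h_m$. Here $s_n=h_n$.

Choose $(n_k)$ such that $h_{n_k}/H_{n_k}$ tends to a vector $L_0$ with rationally independent coordinates, and such that each $\tau_{n_k-j-1}$ is eventually constant. Then $L_j$ exists for every $j$, and it is the image of $L_0$ under an invertible rational matrix. So its coordinates are rationally independent too. In particular, $|h_{n_k-j}\cdot v|\to\infty$ for every nonzero $v\in\Z^\cA$.

By Lemma~\ref{lem:dense}, there is $\theta\in E$ such that, for every $j$, the point $0$ is a limit point of $(\theta h_{n_k-j})_k$ in $\TT^\cA$. For $i\le j$ and large $k$, the vector $h_{n_k-i}$ is the image of $h_{n_k-j}$ under a fixed integer matrix. After a diagonal extraction, we therefore have $\theta h_{n_k-j}\to0$ for every $j$. By Theorem~\ref{thm:sqrt}, we may also assume that the limits $U_j$ exist. Proposition~\ref{prop:key} now provides a nonzero integer vector orthogonal to some $L_j$, which is a contradiction.
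\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eig}]
The assumption on the eigenvalues passes to powers, so we may assume that $\zeta$ is aperiodic and prepared. By Corollary~\ref{cor:flow}, it suffices to treat the flow. Suppose that its spectrum is not purely singular. By Lemmas~\ref{lem:type}, \ref{lem:torus} and~\ref{lem:dense}, there are $m$ and $\theta$ as in Proposition~\ref{prop:key}, with $s=\lambda^m\ell$, such that $0$ is a limit point of $(\theta\lambda^n\ell)_n$.

Since $0$ is fixed by $M$, we can choose $n_k\to\infty$ such that $\theta\lambda^{n_k-j}\ell$ is within $1/k$ of $0$ for $0\le j\le k$. We pass to a subsequence along which the limits $L_j$ and $U_j$ exist. Each $L_j$ is a positive multiple of $\ell$. By \eqref{eq:cocycle}, $U_j=U_{j+1}M$. For $i\ge0$, the matrix $U_{-i}\coloneqq U_0M^i$ is the limit of $H_{n_k}^{-1/2}\cM_{m,n_k+i}(\theta s)$. Thus
\[
U_j=U_{j+1}M\quad\text{and}\quad\|U_j\|\le C\lambda^{-j/2}\qquad\text{for all }j\in\Z .
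\]

Let $\Pi_\mu$ be the spectral projection of $M$ for an eigenvalue $\mu$. If $|\mu|<\sqrt\lambda$, then $U_j\Pi_\mu=U_{j+i}M^i\Pi_\mu$ tends to $0$ as $i\to\infty$, so it vanishes. If $|\mu|>\sqrt\lambda$, then $U_j\Pi_\mu M^i=U_{j-i}\Pi_\mu$ is $O(\lambda^{i/2})$, and again $U_j\Pi_\mu=0$.

The remaining eigenvalues are conjugates of $\lambda$. They are therefore simple, and their left eigenspaces are spanned by Galois conjugates of $\ell$. So the rows of $U_j$ are linear combinations of conjugates of $\ell$. An integer vector orthogonal to $\ell$ is orthogonal to all its conjugates, hence it lies in the kernel of every $U_j$. This contradicts Proposition~\ref{prop:key}.
\end{proof}

Corollary~\ref{cor:irr} follows, since an irreducible characteristic polynomial has simple roots, all conjugate to $\lambda$.

\section{Further examples}\label{sec:examples}

\subsection{Two-letter and bijective substitutions}
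When $\lambda$ is an integer, the periodic points other than $0$ give an arithmetic obstruction. Choose $\ell$ with integer coordinates and put $z=e(t)$. Then $\cM_1(t\ell)=P(z)$ for a matrix $P$ with entries in $\Z[z]$.

\begin{proposition}\label{prop:padic}
Let $\zeta$ be a prepared primitive aperiodic substitution with $\lambda\in\Z$. If its self-similar flow does not have purely singular spectrum, then every prime divisor of $\lambda$ divides all the coefficients of $\det P$.
\end{proposition}
\begin{proof}
Let $q$ be a prime divisor of $\lambda$, and let $\mathfrak q$ be a maximal ideal of the ring of algebraic integers that contains $q$. Let $N$ be coprime to $\lambda$, let $\omega=e(1/N)$, and choose $p\ge1$ with $\lambda^p\equiv1\pmod N$. By Theorem~\ref{thm:char}(3), applied to $x=\ell/N$, the matrix
\[
A=P(\omega)P(\omega^\lambda)\cdots P(\omega^{\lambda^{p-1}})
\]
has an eigenvalue $\eta$ with $\eta\bar\eta=\lambda^p$. All the eigenvalues of $A$ are algebraic integers, and $\eta$ or $\bar\eta$ belongs to $\mathfrak q$. So $\det A$ or $\det\bar A$ belongs to $\mathfrak q$. Hence $\det P$ vanishes modulo $\mathfrak q$ at a primitive $N$-th root of unity.

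Distinct roots of unity of order coprime to $q$ remain distinct modulo $\mathfrak q$. Letting $N$ vary, we see that the reduction of $\det P$ has infinitely many roots, so it is zero.
\end{proof}

\begin{corollary}\label{cor:two}
Let $\zeta$ be a primitive substitution. Its subshift and its self-similar flow have purely singular spectrum in each of the following cases:
\begin{enumerate}
\item $\zeta$ has two letters;
\item $\zeta$ has constant length, and the words $\zeta(a)$ begin with pairwise distinct letters. This includes all bijective substitutions.
\end{enumerate}
\end{corollary}
\begin{proof}
Both assumptions pass to powers and imply (H). So we may assume that $\zeta$ is aperiodic and prepared, and by Corollary~\ref{cor:flow} it suffices to treat the flow. In case (2), $P(0)$ is a permutation matrix, and Proposition~\ref{prop:padic} applies.

In case (1), let $\cA=\{0,1\}$. If $\lambda$ is irrational, we use Corollary~\ref{cor:irr}. Otherwise, consider the row vector $\beta(z)=(1-z^{\ell(0)},1-z^{\ell(1)})$ and the column vector
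\[
v(z)=\Phi(01,t\ell)-\Phi(10,t\ell)=\bigl(1-z^{\ell(1)},\,z^{\ell(0)}-1\bigr)^{\mathsf T}.
\]
A telescoping sum gives $\beta(z)P(z)=\beta(z^\lambda)$. As $P$ is a $2\times2$ matrix, this implies $P(z)v(z^\lambda)=\det P(z)\,v(z)$, that is,
\[
\Phi(\zeta(01),t\ell)-\Phi(\zeta(10),t\ell)=\det P(z)\,v(z).
\]
By aperiodicity, the words $\zeta(01)$ and $\zeta(10)$ are different. Looking at the first position where they differ, we see that the lowest-order term of the left-hand side is $\pm z^k(1,-1)^{\mathsf T}$ for some $k$. So the lowest coefficient of $\det P$ is $\pm1$, and Proposition~\ref{prop:padic} applies again.
\end{proof}

\subsection{A Lebesgue component without eigenvalues}
The Rudin--Shapiro subshift has an odometer as a factor. The following example shows that no such factor is needed. It combines the Golay--Rudin--Shapiro identity with the spacer of Chacon's transformation \cite{Chacon}. Outside the class of substitutions, weakly mixing systems with a Lebesgue component of finite multiplicity go back to Ageev \cite{Ageev}.

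Consider the letters $\mathsf a,\mathsf b,\mathsf c,\mathsf d$ and their barred copies. Let $\zeta$ commute with the bar involution and satisfy
\[
\zeta\colon\begin{cases}
\mathsf a\mapsto\mathsf a\,\mathsf c\,\mathsf d\,\mathsf a\,\bar{\mathsf b}\\
\mathsf b\mapsto\mathsf a\,\mathsf c\,\mathsf d\,\bar{\mathsf a}\,\mathsf b\\
\mathsf c\mapsto\mathsf a\,\mathsf c\,\mathsf d\\
\mathsf d\mapsto\bar{\mathsf a}\,\mathsf c\,\mathsf d .
\end{cases}
\]
Every letter leads to $\mathsf a$, the letter $\mathsf a$ leads to every letter, and $\mathsf a$ occurs in $\zeta(\mathsf a)$. So $\zeta$ is primitive.

\begin{proposition}\label{prop:example}
The subshift $X_\zeta$ is weakly mixing, and Lebesgue measure is absolutely continuous with respect to its maximal spectral type.
\end{proposition}
\begin{proof}
By induction, $\zeta^n(\mathsf{cd})$ is obtained from $\zeta^n(\mathsf b)$ by replacing its last letter $\mathsf b$ with $\mathsf{cd}$. Also, $\zeta^n(\mathsf a)$ and $\zeta^n(\mathsf b)$ have the same length $l_n$, with $l_{n+1}=4l_n+1$.

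Let $u$ be the row vector that is odd under the bar involution, with $u(\mathsf a)=u(\mathsf b)=u(\mathsf c)=1$ and $u(\mathsf d)=0$. Fix $\theta$, and put $P_n=u\,\Phi(\zeta^n(\mathsf a),\theta\one)$ and $Q_n=u\,\Phi(\zeta^n(\mathsf b),\theta\one)$. The word $\zeta^n(\mathsf{cd})$ also gives $Q_n$. With $z=e(\theta l_n)$ and $\omega=e(\theta(2l_n+1))$, we obtain
\[
P_{n+1}=(P_n+zQ_n)+\omega(P_n-zQ_n),\qquad Q_{n+1}=(P_n+zQ_n)-\omega(P_n-zQ_n).
\]
The parallelogram law gives $|P_n|^2+|Q_n|^2=2\cdot4^n\asymp l_n$. So $D_N(\theta\one)$ does not tend to $0$ for any $\theta$, and $\rho_{X_\zeta,\one,0}$ is positive almost everywhere by Proposition~\ref{prop:sqrt}. Since $\sigma_{X_\zeta,\one,0}$ is the sum of the spectral measures of the letter cylinders, the second assertion follows. In particular, $X_\zeta$ is aperiodic.

By \cite{Host}, every measurable eigenvalue $\alpha$ of $X_\zeta$ is continuous. It therefore satisfies $\alpha|\zeta^n(w)|\to0$ modulo $1$ for every return word $w$ to a letter; see \cite{Host} or \cite[Theorem~4.4]{BCE}. The words $\mathsf{acd}$ and $\mathsf a\bar{\mathsf b}$ are return words to $\mathsf a$, as one sees in $\zeta(\mathsf{ac})$. Their images under $\zeta^n$ have lengths $2l_n+1$ and $2l_n$. Hence $\alpha\in\Z$.
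\end{proof}

\begin{remark}
In this example $l_n=(4^{n+1}-1)/3$, so the fixed vector $\gamma$ of Section~\ref{sec:char} cannot be ignored in the presence of a Lebesgue component. When (H) fails, the heights have a non-constant polynomial part. For irrational $\theta$, the set of limit points of $(\theta h_n)$ then contains no periodic point, and our proof of Theorem~\ref{thm:char} for the subshift does not apply, although Theorem~\ref{thm:sqrt} does. We also do not know whether a Lebesgue component can occur when $\lambda$ is irrational.
\end{remark}

\end{document}
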